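\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openquestion}[theorem]{Open Question}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\XX}{\mathbf X}
\newcommand{\oo}{\boldsymbol\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dist}{\operatorname{dist}}
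\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Extrinsic approximation and digits of rational numbers]{Extrinsic approximation on the Cantor set and the digits of rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an integer $g\geq2$, an open arc $I\subseteq\R/\Z$, and $\epsilon>0$. We prove that if $q$ is large and the first $\exp((\log q)^{2/3+\epsilon})$ points of the orbit of $p/q$ under $x\mapsto gx$ avoid $I$, then these points make up the whole orbit. No assumption is made on the factorization of $q$. The exponent $2/3$ cannot be replaced by any number smaller than $1/3$. Earlier results, based on exponential sums, require orbits of length $q^\epsilon$, or $q^{C/\log\log q}$ when $q$ is prime. As an application to Mahler's question on the Cantor set, a rational $p/q$ inside the set has period at most $\exp((\log q)^{2/3+o(1)})$, and one outside the set is at distance at least $\exp(-\exp((\log q)^{2/3+o(1)}))$ from it. The main tool is a nearly optimal growth theorem for the entropy of sums of random variables which are almost invariant under multiplication by $g$.
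\end{abstract}

\maketitle

\section{Introduction}

Fix a set $S\subset\R$. A rational approximation to a point of $S$ is \emph{intrinsic} if it belongs to $S$ and \emph{extrinsic} if it does not. Mahler \cite{Mahler} asked how good approximations of each kind can be when $S$ is the ternary Cantor set $K$. Fishman and Simmons \cite{FS} showed that good extrinsic approximations always exist: every irrational $x\in K$ has infinitely many with $|x-p/q|\leq C/q^2$. The metrical theory of approximation by arbitrary rationals has since advanced considerably; see \cite{BHZ} for Khinchin's theorem on $K$ and \cite{HL} for a Jarn\'ik--Besicovitch theorem near the exponent $2$.

We are concerned with the opposite direction: how close can an extrinsic approximation possibly be? For an algebraic variety defined over $\mathbb Q$, Liouville's argument gives a lower bound which is a power of $q$ (e.g. \cite[Lemma 1]{DD}). The Cantor set satisfies no equation, and the question turns into one about digits: how long can the expansion of $p/q$ go before its first digit $1$? Schleischitz \cite[Theorem 3.4]{Schleischitz} proved that
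\[
\dist(p/q,K)\geq\exp(-Cq^{\log2/\log3})\qquad(p/q\notin K),
\]
and posed the problem of improving this \cite[Problem 1]{Schleischitz}.

The digits of $p/q$ in base $g$ have been studied since Korobov \cite{Korobov} by means of the sums $\sum_je(pg^j/q)$, where $e(x)=e^{2\pi ix}$. The sum over a full period has cancellation once the period exceeds $q^\epsilon$. This is due to Bourgain, Glibichuk and Konyagin \cite{BGK} for prime $q$ and to Bourgain \cite{Bourgain1} in general. For prime $q$, Bourgain \cite{Bourgain2} lowered the threshold to $q^{C/\log\log q}$. To our knowledge these are also the best published thresholds for the weaker conclusion that a given digit occurs. In this paper we lower the threshold for that conclusion to $\exp((\log q)^{2/3+\epsilon})$, for every denominator and for incomplete periods.

{\bf Convention.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$ for a constant $C$. Constants may always depend on the base $g$. In Sections \ref{sectiongrowth} and \ref{sectionmain} they may also depend on $\epsilon$ and $I$. Logarithms are natural unless a base is shown.

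\subsection{An extrinsic analogue of Liouville's theorem}
The main result is the following.

\begin{theorem}\label{theoremmain}
Fix an integer $g\geq2$, a nonempty open arc $I\subseteq\R/\Z$, and $\epsilon>0$. There exists $C>0$ with the following property. Let $p/q$ be a rational number and put
\[
N=C\exp\big((\log q)^{2/3+\epsilon}\big).
\]
If $g^jp/q\notin I$ for all $0\leq j\leq N$, then the orbit $\{g^jp/q\bmod1:j\geq0\}$ has at most $N$ points. In particular, the whole orbit avoids $I$.
\end{theorem}

Thus a given block of digits either occurs among the first $O(\exp((\log q)^{2/3+\epsilon}))$ digits of $p/q$ or never occurs, and in the second case the period is at most of this size. For the Cantor set we obtain a statement about each of Mahler's two kinds of rationals.

\begin{corollary}\label{corollarycantor}
For every $\epsilon>0$ there exists $C>0$ such that:
\begin{itemize}
\item[(i)] if $p/q\in K$, then the ternary expansion of $p/q$ has period at most $C\exp((\log q)^{2/3+\epsilon})$;
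\item[(ii)] if $x\in K$ and $p/q\notin K$, then
\[
\left|x-\frac pq\right|\geq\exp\Big(-C\exp\big((\log q)^{2/3+\epsilon}\big)\Big).
\]
\end{itemize}
\end{corollary}
\begin{proof}
Take $g=3$ and $I=(1/3,2/3)$, so that $K$ consists of the points of $[0,1]$ whose orbits avoid $I$. Part (i) is immediate. In (ii) we may assume $p/q\in[0,1]$. By the theorem, $3^jp/q\in I$ for some $j\leq N$. This point is at distance at least $1/(3q)$ from the complement of $I$, which contains $3^jx$. Hence $|x-p/q|\geq3^{-N-1}/q$.
\end{proof}

The same proof applies to every missing-digit set in $\R$.

\begin{remark*}
The theorem asserts density, and it cannot be upgraded to equidistribution of initial segments of orbits. The digits of $(3^n-1)^{-2}$ in base $3^n$ are $0,1,2,3,\ldots$, so its first $\exp(n^{0.9})$ ternary digits are almost all zero, although its period is $n(3^n-1)$.
\end{remark*}

\subsection{The size of the threshold}
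One might expect the bounds in Corollary \ref{corollarycantor} to hold with $\log q$ in place of $\exp((\log q)^{2/3+\epsilon})$. Elementary examples show that neither does.

\begin{proposition}\label{propositionexamples}
\ \begin{itemize}
\item[(i)] Infinitely many $p/q\in K$ have period at least $\exp((\log q)^{1/3})$.
\item[(ii)] For all $x$ in a residual subset of $K$, infinitely many $p/q\notin K$ satisfy $|x-p/q|<\exp(-(\log q)^2/10)$.
\end{itemize}
\end{proposition}

So Theorem \ref{theoremmain} and Corollary \ref{corollarycantor}(i) have the correct shape, and the best exponent lies in $[1/3,2/3]$. We do not determine it. Part (ii) shows that extrinsic Liouville numbers exist, which was also asked in \cite[Problem 1]{Schleischitz}. A wide gap remains between this example and Corollary \ref{corollarycantor}(ii).

{\bf Overview.} Section \ref{sectionpreliminaries} contains a sketch of the argument and the entropy inequalities we need. Section \ref{sectiondecrement} proves the central estimate, Proposition \ref{propositiondecrement}, and Section \ref{sectiongrowth} deduces the growth theorem from it. Theorem \ref{theoremmain} is proved in Section \ref{sectionmain} and Proposition \ref{propositionexamples} in Section \ref{sectionexamples}. We end with some open questions.

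\section{Sketch of the proof; Preliminaries}\label{sectionpreliminaries}

\subsection{Sketch of the proof of Theorem \ref{theoremmain}}
Suppose that $q$ is prime and that the points $g^Jp/q$, $0\leq J<2N$, are distinct and avoid $I$. Let $w$ be a probability measure spread over the first $N$ of them. For each $j<N$ the image of $w$ under multiplication by $g^j$ misses $I$, so $|\widehat w(n(j)g^j)|\geq c$ for some bounded integer $n(j)$. Let $Y$ be a sum of $s$ random frequencies $\pm n(j)g^j$. We show two things.
\begin{itemize}
\item[(1)] $Y$ is nearly uniform modulo $q$ once $s$ is slightly larger than $\log q/\log N$. No smaller $s$ could work.
\item[(2)] There is a choice of $w$, with atoms of size at most $e^{O(s^2)}/N$, for which the $s$ frequencies behave independently, so that typically $|\widehat w(Y)|\gtrsim c^s$.
\end{itemize}
Together these contradict Parseval's identity if $s^2$ is much smaller than $\log N$. This is the origin of the exponent $2/3$.

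Most of the work is in (1), where we must show that entropy almost doubles when the number of summands doubles. If it does not, we find a random variable whose entropic doubling cannot be lowered by taking linear combinations of copies and conditioning on others. Index $2^t$ copies $X_x$ by $x\in\{0,1\}^t$. The $t$ sums $u_i=\sum_xx_iX_x$ are then nearly independent given the total, and this forces $u_1+\cdots+u_t$ to gain as much entropy as about $\log t$ doublings would give. But this variable is $\sum_x|x|X_x$, where $|x|=\sum_ix_i$. Writing $|x|$ in base $g$ and using invariance under $g$, we find that the gain is that of only $O(\log\log t)$ doublings.

Lowering the doubling by passing to sums and fibres is the method of Gowers, Green, Manners and Tao \cite{GGMT}, and the tree of sums and fibres is Ar\i kan's \cite{Arikan}. Their argument ends by using bounded torsion. In general abelian groups the method loses a logarithm \cite{Raghavan}, which we could not afford; the argument on the cube takes the place of torsion. Cohen and Zakharov \cite{CZ} treated doubling which is only slightly less than maximal in $\mathbb F_2^n$, and the growth of entropy for invariant measures on the circle was studied in \cite{LMP}. Expanding coefficients in a base is a device from Bukh's work on sums of dilates \cite{Bukh}. The measure in (2) comes from a mean-field variational principle, in the spirit of \cite{Eldan}.

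\subsection{Sources}
Let $G$ be a finite abelian group of order coprime to $g$. All random variables take finitely many values. We write $\HH$ for Shannon entropy, $\II$ for mutual information, and $U_\Gamma$ for an independent uniform element of a subgroup $\Gamma$.

\begin{definition}
A \emph{source} on $G$ is a pair $\cX=(X\mid\omega)$ of jointly distributed random variables with $X\in G$. We call $\omega$ the \emph{label}. We identify sources which have the same joint law after renaming the labels and adding to $X$ a function of the label. The \emph{entropy} and \emph{deficiency} of $\cX$ are
\[
\HH(\cX)=\HH(X\mid\omega),\qquad\Delta(\cX)=\log|G|-\HH(\cX).
\]
\end{definition}

Sums of sources are always independent: $\cX+\cY=(X+Y\mid\omega,\omega')$, where $(Y,\omega')$ is independent of $(X,\omega)$. We write $\cX_k$ for the sum of $k$ independent copies of $\cX$. This should not be confused with the dilate $b\cX=(bX\mid\omega)$. For $\Gamma\leq G$ we have the source $\cX\bmod\Gamma$ on $G/\Gamma$, and we put
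\[
\HH_\Gamma(\cX)=\HH(\cX)-\HH(\cX\bmod\Gamma)=\HH(X\mid X\bmod\Gamma,\ \omega).
\]
Both $\HH$ and $\HH_\Gamma$ can only increase when an independent summand is added or part of the label is forgotten. Define
\[
\delta(\cZ;\cX)=\HH(\cX+\cZ)-\HH(\cX),\qquad D(\cX)=\HH(\cX_2)-\HH(\cX),
\]
\[
d(\cX,\cY)=\HH(\cX-\cY)-\tfrac12\HH(\cX)-\tfrac12\HH(\cY).
\]
These quantities are nonnegative. The Ruzsa distance $d$ satisfies the triangle inequality \cite{Tao}, and the Kaimanovich--Vershik inequality \cite{KV} says that $\delta(\cZ;\cX+\cY)\leq\delta(\cZ;\cX)$. Both pass to sources by averaging over labels. The second gives
\begin{equation}\label{KV}
\delta(\cZ_k;\cX)\leq k\,\delta(\cZ;\cX),\qquad\delta(\cX;\cX_{2k})\leq D(\cX_k)/k\leq\Delta(\cX_k)/k.
\end{equation}

We also need the doubling of a source with the label held fixed:
\[
D_0(\cX)=\HH(X+X'\mid\omega)-\HH(X\mid\omega),
\]
where $X'$ is a conditionally independent copy of $X$ given $\omega$. The entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT}, averaged over $\omega$, says that for any jointly distributed $A,B,\omega$, the source $\cW=(A\mid A+B,\omega)$ satisfies
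\begin{equation}\label{BSG}
D_0(\cW)\leq3\II(A;B\mid\omega)+2\HH(A+B\mid\omega)-\HH(A\mid\omega)-\HH(B\mid\omega).
\end{equation}

The next lemma handles dependent summands. We will apply it conditionally on labels.

\begin{lemma}\label{lemmanoise}
Let $T_1,\ldots,T_R\in G$ have any joint law, and let $V_1,\ldots,V_R\in G$ be independent of each other and of $(T_l)_l$. Then
\[
\HH\Big(\sum_lT_l+\sum_lV_l\Big)-\HH\Big(\sum_lV_l\Big)\leq\sum_l\big(\HH(T_l+V_l)-\HH(V_l)\big).
\]
\end{lemma}
\begin{proof}
The left side is the mutual information between $(T_l)_l$ and $\sum_l(T_l+V_l)$. It is at most the mutual information between $(T_l)_l$ and $(T_l+V_l)_l$, which equals $\HH((T_l+V_l)_l)-\sum_l\HH(V_l)$.
\end{proof}

\subsection{Descendants}

\begin{definition}
Let $v_1,\ldots,v_r$ be a basis of $\Z^r$. Take $r$ independent copies of $\cX$, with values $\XX\in G^r$ and labels $\oo$. The sources
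\[
\cY^{(i)}=(v_i\cdot\XX\mid v_1\cdot\XX,\ldots,v_{i-1}\cdot\XX,\ \oo)\qquad(1\leq i\leq r)
\]
are called \emph{descendants} of $\cX$. The \emph{type} of $\cY^{(i)}$ is the basis together with the index $i$. Its \emph{complexity} is at most $n$ if $r\leq n$ and the matrix of the basis and its inverse have entries in $[-n,n]$.
\end{definition}

There are finitely many types of each complexity. A descendant of a descendant is a descendant, with type determined by the two given types: take the tensor product of the two bases. The basic examples are
\[
\cX^+=(X_1+X_2\mid\oo),\qquad\cX^-=(X_2\mid X_1+X_2,\ \oo),
\]
for which $\HH(\cX^\pm)=\HH(\cX)\pm D(\cX)$. For a word $w\in\{+,-\}^r$, let $\cX^w$ be the result of applying these operations in turn, from left to right.

\begin{lemma}\label{lemmadescendants}
Suppose that $-\cX=\cX$.
\begin{itemize}
\item[(i)] For any basis, $\sum_i\HH(\cY^{(i)})=r\HH(\cX)$ and $\sum_iD(\cY^{(i)})\leq rD(\cX)$.
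\item[(ii)] If $\cY$ is a descendant of $\cX$ of complexity at most $n$, then $|\HH(\cY)-\HH(\cX)|$ and $d(\cX,\cY)$ are at most $4n^3D(\cX)$.
\item[(iii)] If $\cY$ is a descendant of $\cX_{k'}$ of complexity at most $n$, and $k'\geq nk$, then $\delta(\cX;\cY)\leq n^2\delta(\cX;\cX_k)$.
\end{itemize}
\end{lemma}
\begin{proof}
We suppress the conditioning on the original labels, and write $v_{<i}\cdot\XX$ for $(v_a\cdot\XX)_{a<i}$.

(i) The first statement is the chain rule. For the second, let $\XX'$ be an independent copy of $\XX$. Then
\begin{align*}
r\HH(\cX_2)&=\sum_i\HH\big(v_i\cdot(\XX+\XX')\bigm| v_{<i}\cdot(\XX+\XX')\big)\\
&\geq\sum_i\HH\big(v_i\cdot(\XX+\XX')\bigm| v_{<i}\cdot\XX,\ v_{<i}\cdot\XX'\big)=\sum_i\big(\HH(\cY^{(i)})+D(\cY^{(i)})\big).
\end{align*}

(ii) The variable $-v_i\cdot\XX$ is a sum of $R\leq n^2$ terms $\pm X_a$. Lemma \ref{lemmanoise}, with each $V_l$ a copy of $\cX$, gives
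\[
\HH(\cY^{(i)})\leq\HH(\cX-\cY^{(i)})\leq\HH(\cX_R)+RD(\cX)\leq\HH(\cX)+2n^2D(\cX).
\]
This holds for all $i$, so (i) gives $\HH(\cY^{(i)})\geq\HH(\cX)-2n^3D(\cX)$. Both assertions follow.

(iii) Now the coordinates $X_a$ of $\XX$ are copies of $\cX_{k'}$. Let $Z$ be an independent copy of $\cX$. Choose $u\in\Z^r$ with entries in $[-n,n]$ such that $v_i\cdot u=1$ and $v_a\cdot u=0$ for $a<i$. Then
\[
\delta(\cX;\cY)=\II(Z;\,v_i\cdot\XX+Z,\ v_{<i}\cdot\XX)\leq\II(Z;\XX+Zu)\leq\sum_a\big(\HH(X_a+u_aZ)-\HH(X_a)\big).
\]
By Lemma \ref{lemmanoise} and the Kaimanovich--Vershik inequality, the $a$th term is at most $|u_a|\,\delta(\cX;\cX_k)$.
\end{proof}

The following lemma is an entropy version of the supermodularity of the function $V\mapsto\dim(V\cap W)$ on subspaces.

\begin{lemma}\label{lemmasupermodular}
Let $\cW$ be a source and let $w$ be uniform on $\{+,-\}^r$. Then
\[
\E\,\big(\HH(\cW)-\HH(\cW^w)\big)_+\leq D(\cW)+rD_0(\cW).
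\]
\end{lemma}
\begin{proof}
Let $B,B'$ be independent copies of an unlabelled variable, and put $\kappa=\HH(B+B')-\HH(B)$. The triangle inequality gives $\HH(B-B')-\HH(B)\leq2\kappa$. Let $A_1,A_2$ be independent copies of a source $\cA$. Conditionally on their labels,
\begin{align*}
\delta(B;\cA^+)+\delta(B;\cA^-)&=\HH(A_1+A_2+B)+\HH(A_2+B'\mid A_1+A_2)-2\HH(\cA)\\
&\leq\HH(A_1+A_2+B,\ A_2+B')-2\HH(\cA)\\
&\leq\HH(A_1+B-B')+\HH(A_2+B')-2\HH(\cA)\\
&\leq2\delta(B;\cA)+2\kappa.
\end{align*}
The last step is the Kaimanovich--Vershik inequality. By induction, $\E\,\delta(B;\cW^w)\leq\delta(B;\cW)+r\kappa$. Also $\delta(B;\cW^w)\geq(\HH(B)-\HH(\cW^w))_+$. Now let $B$ have the conditional law of $\cW$ given a value of its label, average over that value, and use the convexity of $x\mapsto x_+$.
\end{proof}

\subsection{Invariance}
Call two sources \emph{$\tau$-close} if they have representatives whose joint laws are within $\tau$ in total variation. Couple these representatives and condition on whether they agree. This shows that the entropies differ by at most
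\begin{equation}\label{continuity}
\sqrt\tau\,(2+\log|G|).
\end{equation}
Closeness is preserved by dilations, by quotients, and by adding the same source to both.

\begin{definition}
A source $\cX$ is \emph{$\tau$-invariant} if $-\cX=\cX$ and $g\cX$ is $\tau$-close to $\cX$.
\end{definition}

If $\cX$ is $\tau$-invariant, then so are its quotients. Moreover $\cX_k$ is $k\tau$-invariant, and a descendant of complexity at most $n$ is $n\tau$-invariant. For the last statement, note that multiplication by $g$ is a bijection of $G$ which commutes with linear forms.

\section{Lowering the doubling of an invariant source}\label{sectiondecrement}

Plot the points $(\HH(\cY),D(\cY))$ as $\cY$ runs over the descendants of $\cX$. The next proposition says that no line through the point of $\cX$ with slope in $(-1,1)$ can support this set from below.

\begin{proposition}\label{propositiondecrement}
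For every $\sigma\in(0,1)$ there exists $n$, depending only on $\sigma$ and $g$, with the following property. Let $|\rho|\leq1-\sigma$, and let $\cX$ be a $\tau$-invariant source with $D(\cX)>0$ and $\sqrt\tau\,(2+\log|G|)\leq D(\cX)/n$. Then $\cX$ has a descendant $\cY$ of complexity at most $n$ such that
\[
D(\cY)\leq D(\cX)+\rho\big(\HH(\cY)-\HH(\cX)\big)-D(\cX)/n.
\]
\end{proposition}

\begin{proof}
Suppose that there is a counterexample $(G,\cX,\rho_n)$ for each $n$. There are countably many types. By Lemma \ref{lemmadescendants} we may pass to a subsequence along which $\rho_n\to\rho\in(-1,1)$ and, for each type of descendant $\cY$, the limits
\[
\bar H(\cY)=\lim\frac{\HH(\cY)-\HH(\cX)}{D(\cX)},\quad\bar D(\cY)=\lim\frac{D(\cY)}{D(\cX)},\quad\bar D_0(\cY)=\lim\frac{D_0(\cY)}{D(\cX)}
\]
exist, the last in $[0,\infty]$. In the rest of the proof, types are fixed before the limit is taken.

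Put $\ell(h)=1+\rho h$. By assumption $\bar D(\cY)\geq\ell(\bar H(\cY))$ for all $\cY$. Sum this over the descendants belonging to one basis. Lemma \ref{lemmadescendants}(i) shows that equality must hold:
\begin{equation}\label{line}
\bar D(\cY)=\ell(\bar H(\cY)).
\end{equation}
Consequently
\begin{equation}\label{steps}
\bar H(\cY^\pm)=\bar H(\cY)\pm\bar D(\cY),\qquad\bar D(\cY^\pm)=(1\pm\rho)\bar D(\cY).
\end{equation}
The two maps $h\mapsto h\pm\ell(h)$ commute, so $\bar H(\cX^w)$ is unchanged when the letters of $w$ are permuted.

\begin{claim}\label{claimself}
There exists $c_0>0$ such that $\bar D_0(\cW)\geq c_0\bar D(\cW)$ for every descendant $\cW$.
\end{claim}
\begin{proof}
By \eqref{steps} we have $\bar H(\cW^w)-\bar H(\cW)=\bar D(\cW)M_r(w)$, where
\[
M_r(w)=\frac1\rho\Big(\prod_{i=1}^r(1+\rho w_i)-1\Big)\ \text{ if }\rho\neq0,\qquad M_r(w)=\sum_{i=1}^rw_i\ \text{ if }\rho=0.
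\]
If $\rho=0$ then $\E(-M_r)_+\to\infty$ as $r\to\infty$. If $\rho\neq0$, the product has mean $1$ and tends to $0$ in probability, so $\E(-M_r)_+\to1/|\rho|>1$. In either case we can fix $r$ with $\E(-M_r)_+>1$. The claim follows from Lemma \ref{lemmasupermodular}.
\end{proof}

Let $t$ be a large power of $2$. Take independent copies $X_x$ of $\cX$, indexed by $x\in\{0,1\}^t$, with labels $\oo$. Put
\[
S=\sum_xX_x,\qquad u_i=\sum_xx_iX_x\quad(1\leq i\leq t).
\]
The coefficient vectors of $S,u_1,\ldots,u_t$ are part of a basis of $\Z^{2^t}$, namely the basis of multilinear monomials in $x$. So we may define
\[
F(m)=\bar H\big((u_1+\cdots+u_m\mid S,\oo)\big)\qquad(1\leq m\leq t).
\]
Write $+^a$ for a word of $a$ plus signs. By symmetry, each source $(u_i\mid S,\oo)$ has the same entropy as $\cX^{+^{t-1}-}$. In particular $F(1)=\bar H(\cX^{+^{t-1}-})$.

\begin{claim}\label{claimlower}
There exists $c_1\in(0,1)$, independent of $t$, such that $F(2m)\geq F(m)+c_1\ell(F(m))$ whenever $2m\leq t$.
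\end{claim}
\begin{proof}
The source $\cX^{+^{i-1}-+^{t-i}}$ is the variable $u_i$, labelled by $\oo$ and by all the sums $\sum_{x_1,\ldots,x_i}X_x$ with $x_{i+1},\ldots,x_t$ fixed. This label determines $S,u_{i+1},\ldots,u_t$. Since permuting the letters does not change $\bar H$, we get
\[
\HH(u_i\mid S,u_{i+1},\ldots,u_t,\oo)\geq\HH(\cX^{+^{i-1}-+^{t-i}})=\HH(u_i\mid S,\oo)-o(D(\cX)).
\]
Summing over $i$ gives $\HH(u_1,\ldots,u_t\mid S,\oo)\geq\sum_i\HH(u_i\mid S,\oo)-o(D(\cX))$. Hence $A=u_1+\cdots+u_m$ and $B=u_{m+1}+\cdots+u_{2m}$ satisfy $\II(A;B\mid S,\oo)=o(D(\cX))$. By symmetry they have the same entropy given $(S,\oo)$.

The source $\cW=(A\mid A+B,S,\oo)$ is a descendant. Put $y=F(2m)-F(m)$. Then $\bar H(\cW)=F(m)-y$, and \eqref{BSG} gives $\bar D_0(\cW)\leq2y$. In particular $y\geq0$. By Claim \ref{claimself} and \eqref{line},
\[
2y\geq c_0\,\ell(F(m)-y)\geq c_0\big(\ell(F(m))-y\big).
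\]
We may take $c_1=c_0/(2+c_0)$.
\end{proof}

The next claim is the only place where multiplication by $g$ is used.

\begin{claim}\label{claimupper}
We have $F(t)\leq\bar H(\cX^{+^{t+b}})$ for some integer $0\leq b\lesssim_\rho\log\log t$.
\end{claim}
\begin{proof}
We have $u_1+\cdots+u_t=\sum_x|x|X_x$, where $0\leq|x|\leq t$. Let $R=2^a$ be the least power of $2$ exceeding $(g-1)(1+\log_gt)$. Expanding $|x|$ in base $g$, we find exponents $b_l\geq0$ and sets $P_l\subseteq\{0,1\}^t$, possibly empty, such that
\[
u_1+\cdots+u_t=\sum_{l=1}^Rg^{b_l}\sum_{x\in P_l}X_x.
\]
Let $\kappa\geq1$ be an integer, and put $\cS=\cX_{2^t}$ and $\cV=\cS_{2^\kappa}$. Apply Lemma \ref{lemmanoise} with $V_l$ a copy of $g^{b_l}\cV$. Since multiplication by $g$ preserves entropy,
\[
\HH(u_1+\cdots+u_t\mid\oo)\leq\HH\Big(\sum_{l=1}^Rg^{b_l}\cV\Big)+R\,\delta(\cS;\cV).
\]
Remove the factors of $g$ one at a time and use \eqref{continuity}. This shows that the first term on the right is $\HH(\cV_R)+o(D(\cX))$. By \eqref{KV}, $\delta(\cS;\cV)\leq2^{1-\kappa}D(\cS_{2^{\kappa-1}})$. Passing to the limit and using \eqref{steps}, we get
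\[
F(t)\leq\bar H(\cX^{+^{t+\kappa+a}})+2^{a+1-\kappa}(1+\rho)^{t+\kappa-1}.
\]
Choose $\kappa=\lceil(a+1)\log_2(2/(1+\rho))\rceil$. Then the last term is at most $(1+\rho)^{t+\kappa+a}=\bar D(\cX^{+^{t+\kappa+a}})$. So the claim holds with $b=\kappa+a+1$.
\end{proof}

To compare the two claims, put $\theta(h)=\int_0^hdy/\ell(y)$ on the interval where $\ell>0$. This interval contains every $\bar H(\cX^w)$. Therefore it contains $F(1)\leq F(2)\leq F(4)\leq\cdots\leq F(t)$. For $|c|\leq1$, the map $h\mapsto h+c\,\ell(h)$ changes $\theta$ by $\rho^{-1}\log(1+c\rho)$, or by $c$ if $\rho=0$. Thus Claim \ref{claimlower} gives
\[
\theta(F(t))-\theta(F(1))\gtrsim_\rho\log t.
\]
Claim \ref{claimupper} and \eqref{steps} show that the same difference is $O_\rho(\log\log t)$. For large $t$ this is a contradiction.
\end{proof}

Slope zero gives a Freiman--Ruzsa theorem for invariant sources, with linear bounds.

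\begin{corollary}\label{corollarysubgroup}
There exists $C_0=C_0(g)\geq1$ such that for every $\tau$-invariant source $\cX$ with $\tau\leq(2+\log|G|)^{-C_0}$, there is a subgroup $\Gamma\leq G$ with
\[
\HH(\cX\bmod\Gamma)+\big(\log|\Gamma|-\HH_\Gamma(\cX)\big)\leq C_0D(\cX).
\]
\end{corollary}
\begin{proof}
The left side equals $2d(\cX,U_\Gamma)$. By \cite[Proposition 1.3]{GMT} there is an absolute constant $\epsilon_0>0$ with the following property: if an unlabelled variable $Y_0$ has $d(Y_0,Y_0)\leq\epsilon_0$, then $d(Y_0,U_\Gamma)\leq12\,d(Y_0,Y_0)$ for some subgroup $\Gamma$.

Apply Proposition \ref{propositiondecrement} repeatedly, with $\sigma=1/2$ and $\rho=0$, for as long as the doubling $D$ exceeds $\epsilon_0/2$. Each step multiplies $D$ by at most $1-1/n$, so there are $O(\log(2+\log|G|))$ steps. Each step multiplies $\tau$ by $n$, so the hypothesis of the proposition holds throughout if $C_0$ is large. Let $\cY$ be the final source. Lemma \ref{lemmadescendants}(ii) and summation of a geometric series give $d(\cX,\cY)\lesssim D(\cX)$.

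Since $d(\cY,\cY)=D(\cY)$, some value of the label of $\cY$ gives a variable $Y_0$ with $d(Y_0,\cY)\leq D(\cY)$. Then $d(Y_0,Y_0)\leq2D(\cY)\leq\epsilon_0$. The quoted result and the triangle inequality complete the proof.
\end{proof}

The other slopes show that any doubling short of the maximum can be driven down to a small one.

\begin{corollary}\label{corollarysharp}
For all $\sigma,c\in(0,1)$ there exists $n$ with the following property. Let $E$ be either $\HH$ or $\Delta$. Let $\cX$ be a $\tau$-invariant source with
\[
E(\cX)>0,\qquad D(\cX)\leq(1-\sigma)E(\cX),\qquad\sqrt\tau\,(2+\log|G|)\leq E(\cX)/n.
\]
Then $\cX$ has a descendant $\cY$ of complexity at most $n$ with $E(\cY)\geq E(\cX)/n$ and $D(\cY)\leq cE(\cY)$.
\end{corollary}
\begin{proof}
Let $n_0\geq2$ be given by Proposition \ref{propositiondecrement}. Suppose that the ratio $\varrho=D(\cX)/E(\cX)$ exceeds $c$. Apply the proposition with $\rho=\varrho$ if $E=\HH$, and with $\rho=-\varrho$ if $E=\Delta$. It gives a descendant $\cY$ with
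\[
0\leq D(\cY)\leq\varrho\big(E(\cY)-E(\cX)/n_0\big).
\]
Thus $E(\cY)\geq E(\cX)/n_0$. Also $E(\cY)\leq n_0E(\cX)$ by Lemma \ref{lemmadescendants}(i), so $D(\cY)/E(\cY)\leq(1-n_0^{-2})\varrho$. After a bounded number of such steps the ratio is at most $c$. The condition on $\tau$ holds at each step if $n$ is large enough.
\end{proof}

\section{Growth of entropy}\label{sectiongrowth}

A source which has a fraction $1/Q$ of the maximal entropy needs about $Q$ summands at least to become nearly uniform. For invariant sources, slightly more than this is enough.

\begin{theorem}\label{theoremgrowth}
Fix $\epsilon\in(0,1)$ and let $q$ be sufficiently large. Suppose that $|G|\leq q$ and $1\leq Q\leq\log q$. Let $\cX$ be an $\exp(-(\log q)^{1/2})$-invariant source on $G$ such that
\[
\HH(\cX\bmod\Gamma)\geq\frac1Q\log|G/\Gamma|\qquad\text{for all }\Gamma\leq G.
\]
Then $\Delta(\cX_m)\leq1$ for all $m\geq Q(\log q)^\epsilon$.
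\end{theorem}

\begin{proof}
Write $\Lambda=\log q$. Every source below is built from $\Lambda^{O(1)}$ copies of $\cX$, and Corollary \ref{corollarysharp} is only applied when $E\geq(\log2)/\Lambda$. So the conditions on $\tau$ in Corollaries \ref{corollarysubgroup} and \ref{corollarysharp} always hold. Let $m_0$ be the power of $2$ with $Q\Lambda^{\epsilon/4}\leq m_0<2Q\Lambda^{\epsilon/4}$, and put $\cZ=\cX_{m_0}$.

\begin{claim}\label{claimlow}
There is a constant $\lambda\in(0,1)$ such that $\HH(\cZ\bmod\Gamma)\geq\lambda\log|G/\Gamma|$ for all $\Gamma\leq G$.
\end{claim}
\begin{proof}
Define $\sigma$ by $2-\sigma=2^{1-\epsilon/10}$. Since $m_0\leq\Lambda^2$, we have $(2-\sigma)^{\log_2m_0}>Q$. Let $n$ be given by Corollary \ref{corollarysharp} for this $\sigma$ and for $c=1/(2C_0)$. Consider the independent sum
\[
\cS=\sum_{b=1}^nb\,\cZ_n.
\]
We have $\HH(\cS\bmod\Gamma)\leq n^2\HH(\cZ\bmod\Gamma)$. So it suffices to show that the quantity $\HH(\cS\bmod\Gamma)-\frac12\log|G/\Gamma|$ is never negative.

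Suppose that its minimum is negative and is attained at $\Gamma_0$. Then $\Gamma_0\neq G$. Replace $G$ by $G/\Gamma_0$ and every source by its quotient. Minimality now says that $\HH_\Gamma(\cS)\leq\frac12\log|\Gamma|$ for all $\Gamma\leq G$.

Let $k\leq m_0$, and let $\cY$ be a descendant of $\cX_k$ of complexity at most $n$. Since $-\cX=\cX$, the source $\cS$ can be obtained from $\cY$ by forgetting part of the label and adding an independent summand. Hence $\HH_\Gamma(\cY)\leq\frac12\log|\Gamma|$ for all $\Gamma$. Taking the subgroup given by Corollary \ref{corollarysubgroup}, we get
\[
\HH(\cY)=\HH(\cY\bmod\Gamma)+\HH_\Gamma(\cY)\leq\HH(\cY\bmod\Gamma)+\log|\Gamma|-\HH_\Gamma(\cY)\leq C_0D(\cY).
\]
So the conclusion of Corollary \ref{corollarysharp} fails for $\cX_k$ and $E=\HH$. It follows that $\HH(\cX_{2k})\geq(2-\sigma)\HH(\cX_k)$ for all $k\leq m_0$. Therefore $\HH(\cZ)>Q\,\HH(\cX)\geq\log|G|$, which is impossible.
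\end{proof}

Put $\Delta_i=\Delta(\cZ_{2^i})$ and $J=\lfloor(\epsilon/4)\log_2\Lambda\rfloor$. Since $2^{2J}m_0\leq Q\Lambda^\epsilon$, it is enough to prove that $\Delta_{2J}\leq1$. Suppose not. With $\gamma=4/\epsilon$, we then have
\[
\log(\Delta_0/\Delta_{2J})\leq\log\Lambda\leq\gamma J.
\]
Let $n$ now be given by Corollary \ref{corollarysharp} for $\sigma=e^{-3\gamma}$ and $c=\lambda/(2C_0)$, and put $L=\lceil\log_2n\rceil+1$. The sequence $\Delta_i$ is nonincreasing. So by Markov's inequality, each of the inequalities
\begin{equation}\label{slow}
\Delta_{i+1}\geq e^{-3\gamma}\Delta_i,\qquad\Delta_{i-L}\leq e^{3\gamma L}\Delta_i
\end{equation}
fails for at most a third of the indices $J\leq i<2J$. Fix an index for which both hold.

The first inequality says that $D(\cZ_{2^i})\leq(1-\sigma)\Delta_i$. Hence $\cZ_{2^i}$ has a descendant $\cY$ of complexity at most $n$ with $\Delta(\cY)\geq\Delta_i/n$ and $D(\cY)\leq c\Delta(\cY)$. Corollary \ref{corollarysubgroup} gives a subgroup $\Gamma$ for which the nonnegative numbers $a=\HH(\cY\bmod\Gamma)$ and $b=\log|\Gamma|-\HH_\Gamma(\cY)$ satisfy $a+b\leq\lambda\Delta(\cY)/2$. Note that $\log|G/\Gamma|=\Delta(\cY)+a-b$. Since $\HH(\cY+\cZ)\geq\HH(\cZ\bmod\Gamma)+\HH_\Gamma(\cY)$, Claim \ref{claimlow} gives
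\[
\delta(\cZ;\cY)\geq\lambda\log|G/\Gamma|-a\geq\lambda\Delta(\cY)-(a+b)\geq\frac{\lambda}{2n}\Delta_i.
\]
On the other hand, Lemma \ref{lemmadescendants}(iii), \eqref{KV} and \eqref{slow} give
\[
\delta(\cZ;\cY)\leq n^2\delta(\cZ;\cZ_{2^{i-L+1}})\leq n^22^{L-i}\Delta_{i-L}\leq n^22^{L-J}e^{3\gamma L}\Delta_i.
\]
Since $J\to\infty$ with $q$, these bounds are incompatible.
\end{proof}

\section{Proof of Theorem \ref{theoremmain} (Orbits which avoid an arc)}\label{sectionmain}

After at most $\lceil\log_2q\rceil$ steps, the orbit of $p/q$ reaches a fraction whose reduced denominator divides $q$ and is coprime to $g$. Bounded denominators are absorbed by the constant $C$, and $\epsilon$ is arbitrary. So we may assume that $q$ is large, $\gcd(pg,q)=1$ and $\epsilon<1/20$, and it suffices to prove the following. Put
\[
\Lambda=\log q,\qquad N=\lceil\exp(\Lambda^{2/3+5\epsilon})\rceil.
\]
If $g^jp/q\notin I$ for all $0\leq j<2N$, then the orbit of $p/q$ has at most $N$ points.

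There are constants $M\in\mathbb N$ and $c\in(0,1)$ such that
\begin{equation}\label{gap}
\max_{1\leq n\leq M}|\widehat\nu(n)|\geq c\quad\text{for every probability measure $\nu$ on }(\R/\Z)\setminus I.
\end{equation}
Indeed, otherwise Lebesgue measure would be a weak limit of measures supported on this closed set. Define
\[
Q=\Lambda^{1/3},\quad m=\lceil Q\Lambda^\epsilon\rceil,\quad L=M!,\quad k_0=\lceil Lm\Lambda^\epsilon\rceil,\quad s=(2L)^{\lceil1/\epsilon\rceil}k_0.
\]
Note that $s\lesssim\Lambda^{1/3+2\epsilon}$.

Let $X=\pm g^j\in\Z/q\Z$, where the sign and $j\in\{0,\ldots,N-1\}$ are uniform and independent. Choose a subgroup $G\leq\Z/q\Z$ which minimizes
\[
\log|G|+Q\,\HH(X\bmod G).
\]
Let $q_1=q/|G|$ and $q_2=|G|$, and let $t_i$ be the order of $g$ modulo $q_i$. We will show that both orders are small. We use twice the following observation:
\begin{equation}\label{atoms}
g^j\bmod q_i\text{ takes each value with probability at most }2/\min(N,t_i).
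\end{equation}
Comparing $G$ with the whole group gives $\HH(X\bmod G)\leq\Lambda/Q$. Since $X\bmod G$ is $X\bmod q_1$, it follows from \eqref{atoms} that
\begin{equation}\label{t1}
t_1\leq2\exp(\Lambda^{2/3}).
\end{equation}

Regard $\cX=(X\mid X\bmod G)$ as a source on $G$, by subtracting from $X$ a fixed representative of its coset. This source is $(1/N)$-invariant. For $\Gamma\leq G$, the choice of $G$ gives
\[
\HH(\cX\bmod\Gamma)=\HH(X\bmod\Gamma)-\HH(X\bmod G)\geq\frac1Q\log|G/\Gamma|.
\]
Hence $\Delta(\cX_m)\leq1$ by Theorem \ref{theoremgrowth}.

For a function $n:\{0,\ldots,N-1\}\to\{1,\ldots,M\}$, put $B=n(j)X$. Let $Y=B_1+\cdots+B_s$ be a sum of independent copies of $B$. The variable $B$ need not be nearly invariant, but $Y$ is nevertheless spread out along the cosets of $G$.

\begin{claim}\label{claimcolours}
For every such function $n$, we have $\HH(Y+U_G)-\HH(Y)\lesssim m$.
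\end{claim}
\begin{proof}
Consider the following sources on $G$:
\[
\cX'=(X\mid X\bmod G,\ n(j)),\qquad\cB=(B\mid X\bmod G,\ n(j)).
\]
Given their common label, $LX$ is the sum of $L/n(j)\leq L$ terms, each equal to $B$. Revealing $n(j)$ lowers any entropy by at most $\log M$. So Lemma \ref{lemmanoise} and \eqref{KV} give, for every $k$,
\begin{align*}
\delta(L\cX;\cB_{2Lk})&\leq\delta(L\cX';\cB_{2Lk})+\log M\\
&\leq L\,\delta(\cB;\cB_{2k})+\log M\leq\frac Lk\Delta(\cB_k)+\log M.
\end{align*}
Since $G$ is cyclic, multiplication by $L$ has kernel of size at most $L$. Thus $\Delta(L\cX_m)\leq1+\log L$. For $k\geq k_0$ we obtain, by \eqref{KV},
\[
\Delta(\cB_{2Lk})\leq\Delta(L\cX_m)+m\,\delta(L\cX;\cB_{2Lk})\leq\Lambda^{-\epsilon}\Delta(\cB_k)+O(m).
\]
Start from $\Delta(\cB_{k_0})\leq\Lambda$ and iterate $\lceil1/\epsilon\rceil$ times. This gives $\Delta(\cB_s)\lesssim m$. Finally, the label of $\cB_s$ determines $Y\bmod G$, so
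\[
\HH(Y+U_G)-\HH(Y)=\log|G|-\HH(Y\mid Y\bmod G)\leq\Delta(\cB_s).\qedhere
\]
\end{proof}

For a probability vector $w$ on $\{0,\ldots,N-1\}$ and $y\in\Z/q\Z$, write
\[
\widehat w(y)=\sum_Jw(J)\,e(yg^Jp/q).
\]

\begin{claim}\label{claimweight}
There exist a probability vector $w$ with $\max_Jw(J)\leq e^{O(s^2)}/N$ and a function $n$ such that $\PP(|\widehat w(Y)|\geq c^s/2)\geq1/2$.
\end{claim}
\begin{proof}
Give $\mathbb C^{N\times M}$ the real inner product $\langle y,z\rangle=\re\frac1N\sum_{j,n}y_{j,n}\overline{z_{j,n}}$, where $0\leq j<N$ and $1\leq n\leq M$. For $0\leq J<N$ let $v(J)$ be the vector with entries $e(ng^{J+j}p/q)$. Then $\|v(J)\|^2=M$. Let $T=C_1s^2$, where $C_1$ is a large constant. Choose $y$ maximizing
\[
\Phi(y)=\log\sum_J\exp\big(2T\langle y,v(J)\rangle\big)-T\|y\|^2,
\]
and let $w(J)$ be proportional to $\exp(2T\langle y,v(J)\rangle)$. The gradient of $\Phi$ vanishes at $y$, which means that $y=\sum_Jw(J)v(J)$. In particular $\|y\|^2\leq M$, and so $w(J)\leq e^{4TM}/N$. For any $z$, the inequality $\Phi(y+z/2T)\leq\Phi(y)$ reads
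\begin{equation}\label{subgaussian}
\sum_Jw(J)\exp\langle z,v(J)-y\rangle\leq\exp(\|z\|^2/4T).
\end{equation}

The entries of $y$ are $y_{j,n}=\widehat w(ng^j)$. For fixed $j$, they are Fourier coefficients of a probability measure carried by the points $g^{J+j}p/q\notin I$. By \eqref{gap} we can choose $n(j)$ with $|y_{j,n(j)}|\geq c$. Put $f_j(J)=v(J)_{j,n(j)}/y_{j,n(j)}$, so that $|f_j|\leq1/c$. Let $J,J'$ be independent with law $w$, and define
\[
\alpha=\re\frac1N\sum_j(f_j(J')-1),\qquad\beta=\re\frac1N\sum_j\big(f_j(J)\overline{f_j(J')}-1\big).
\]
Then $\alpha=\langle z_0,v(J')-y\rangle$ and $\beta-\alpha=\langle z(J'),v(J)-y\rangle$, where $z_0$ and $z(J')$ have norm at most $c^{-2}$. Apply \eqref{subgaussian} first in $J$ and then in $J'$. For $\xi\in\{\alpha,\beta\}$ this gives
\[
\E\,e^{\pm2s\xi}\leq\exp\big(2s^2/(Tc^4)\big)=\exp\big(2/(C_1c^4)\big).
\]
Now $|(1+\xi)^s-1|\leq e^{s|\xi|}-1\leq|e^{s\xi}-e^{-s\xi}|$, and the mean square of the last expression is at most $2\exp(2/(C_1c^4))-2$. So if $C_1$ is large, then $\E|(1+\xi)^s-1|\leq1/24$.

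Consider $Z=\widehat w(Y)/\prod_i\widehat w(B_i)$. If $B_i=\pm n(j_i)g^{j_i}$, then $Z$ is the $w$-average of the product of the functions $f_{j_i}$, each conjugated when the sign is negative. Averaging over the signs and the $j_i$ gives
\[
\E Z=\E(1+\alpha)^s,\qquad\E|Z|^2=\E(1+\beta)^s.
\]
Hence $\E|Z-1|^2\leq1/8$, and $|Z|\geq1/2$ with probability at least $1/2$. Since $|\widehat w(B_i)|\geq c$, the claim follows.
\end{proof}

Fix such $w$ and $n$, and let $\Sigma=\{y\in\Z/q\Z:|\widehat w(y)|\geq c^s/2\}$. Recall that $p$ is coprime to $q$. By orthogonality and \eqref{atoms}, the mean of $|\widehat w|^2$ over any coset of $G$ is at most
\[
\sum_{g^J\equiv g^{J'}\ (\mathrm{mod}\ q_2)}w(J)w(J')\leq\frac{e^{O(s^2)}}{\min(N,t_2)}.
\]
Therefore $\PP(Y+U_G\in\Sigma)\leq e^{O(s^2)}/\min(N,t_2)$, whereas $\PP(Y\in\Sigma)\geq1/2$. The quantity $\HH(Y+U_G)-\HH(Y)$ is the Kullback--Leibler divergence of $Y$ from $Y+U_G$. The data processing inequality, applied to the indicator of $\Sigma$, shows that it is at least $\frac12\log\min(N,t_2)-O(s^2)$. By Claim \ref{claimcolours},
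\[
\log\min(N,t_2)\lesssim s^2\lesssim\Lambda^{2/3+4\epsilon}.
\]
Since $q$ is large, the minimum must be $t_2$. Put $t=t_1t_2$. Then $g^t-1$ is divisible by both $q_1$ and $q_2$. Together with \eqref{t1}, this gives
\begin{equation}\label{unipotent}
q\mid(g^t-1)^2,\qquad t\leq\exp\big(O(\Lambda^{2/3+4\epsilon})\big).
\end{equation}

It remains to remove the square. Let $x=p/q$ and $\vartheta=(g^t-1)x$, viewed in $\R/\Z$. By \eqref{unipotent} and the binomial theorem,
\begin{equation}\label{rotation}
g^{i+tr}x=g^ix+rg^i\vartheta\qquad(i,r\geq0).
\end{equation}
Fix an integer $R>1/|I|$, and let $F\subset\R/\Z$ be the set of points of order at most $R$. Put $\eta=1/(2gR^2)$. We have $gF\subseteq F$, and the points of $F$ are $R^{-2}$-separated. So $\dist(gy,F)=g\dist(y,F)$ whenever $\dist(y,F)<\eta$. If instead $\dist(y,F)\geq\eta$, then the multiples of $y$ meet every translate of $I$. By compactness there is a constant $R'$ such that, for all such $y$, the multiples $0,y,\ldots,R'y$ already do so.

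Suppose that $\vartheta\notin F$. Then $\dist(\vartheta,F)\geq1/(qR)$, so $\dist(g^i\vartheta,F)\geq\eta$ for some $i\lesssim\Lambda$. By \eqref{rotation}, $g^{i+tr}x\in I$ for some $r\leq R'$. Since $i+tR'<2N$, this contradicts our hypothesis. Hence $\vartheta$ has order $r\leq R$, and \eqref{rotation} gives $g^{tr}x=x$. The orbit of $x$ therefore has at most $tR\leq N$ points. \qed

\section{Proof of Proposition \ref{propositionexamples} (Long periods and close approximations)}\label{sectionexamples}

(i) Let $\ell_1,\ldots,\ell_k$ be the first $k$ primes, and put
\[
\frac pq=\sum_{i=1}^k\frac{2\cdot3^i}{3^{k\ell_i}-1}.
\]
The $i$th term has the digit $2$ at the positions congruent to $-i$ modulo $k\ell_i$, and zeros elsewhere. These sets of positions lie in different classes modulo $k$, so $p/q\in K$. If $P$ is a period, then the shift by $kP$ preserves the digits in each class modulo $k$, and so $\ell_i\mid P$ for each $i$. Thus $\log P\geq\log k!\gtrsim k\log k$, while $\log q\lesssim k\sum_i\ell_i\lesssim k^3\log k$. For large $k$ we get $\log P\geq(\log q)^{1/3}$.

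(ii) For $a\geq3$ put $b=a(a+1)$ and
\[
y_a=\frac2{3^a-1}+\frac2{3^{a+1}-1}.
\]
The two terms have the digit $2$ at the multiples of $a$ and of $a+1$ respectively, and these first coincide at position $b$. Hence $y_a=z+4\cdot3^{-b}+u$, where $0<u<3^{-b}$ and $z\in K$ has no nonzero digit after position $b-2$. So $y_a$ lies in the gap $(z+3^{1-b},z+2\cdot3^{1-b})$ of $K$.

Prefix the expansion of $y_a$ with any word of $l<a$ digits from $\{0,2\}$. The result is a rational $p/q\notin K$ with $q\leq3^{3a}$. Its distance from a point of $K$ beginning with that word is less than
\[
3^{-a^2}\leq\exp(-(\log q)^2/10).
\]
So for each $r\in\mathbb N$, the set of $x\in K$ for which some $p/q\notin K$ satisfies
\[
|x-p/q|<\min\big(1/r,\ \exp(-(\log q)^2/10)\big)
\]
is open and dense in $K$. The intersection of these sets has the required property. \qed

\section{Open questions}

\begin{openquestion}
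What is the best exponent in Theorem \ref{theoremmain}? Our value $2/3$ comes from the factor $e^{O(s^2)}$ in Claim \ref{claimweight}. If this could be replaced by $\exp(s^{1+o(1)})$, the same argument would give $1/2$.
\end{openquestion}

\begin{openquestion}
Is $\dist(p/q,K)\geq\exp(-C(\log q)^A)$ for all $p/q\notin K$ and some constants $A$ and $C$? Proposition \ref{propositionexamples}(ii) shows that $A\geq2$ is necessary. Proposition \ref{propositionexamples}(i) shows that such a bound cannot be obtained by bounding the period.
\end{openquestion}

\begin{thebibliography}{99}

\bibitem{Arikan} E. Ar\i kan, \emph{Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels}, IEEE Trans. Inform. Theory \textbf{55} (2009), 3051--3073.

\bibitem{BHZ} T. B\'enard, W. He, and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv:2409.08061.

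\bibitem{Bourgain1} J. Bourgain, \emph{Exponential sum estimates over subgroups of $\Z_q^*$, $q$ arbitrary}, J. Anal. Math. \textbf{97} (2005), 317--355.

\bibitem{Bourgain2} J. Bourgain, \emph{Multilinear exponential sums in prime fields under optimal entropy condition on the sources}, Geom. Funct. Anal. \textbf{18} (2009), 1477--1502.

\bibitem{BGK} J. Bourgain, A. A. Glibichuk, and S. V. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. (2) \textbf{73} (2006), 380--398.

\bibitem{Bukh} B. Bukh, \emph{Sums of dilates}, Combin. Probab. Comput. \textbf{17} (2008), 627--639.

\bibitem{CZ} A. Cohen and D. Zakharov, \emph{Moderate-doubling sets in $\mathbb F_2^n$ intersect subspaces}, arXiv:2512.19884.

\bibitem{DD} H. Dickinson and M. M. Dodson, \emph{Simultaneous Diophantine approximation on the circle and Hausdorff dimension}, Math. Proc. Cambridge Philos. Soc. \textbf{130} (2001), 515--522.

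\bibitem{Eldan} R. Eldan, \emph{Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations}, Geom. Funct. Anal. \textbf{28} (2018), 1548--1596.

\bibitem{FS} L. Fishman and D. Simmons, \emph{Extrinsic Diophantine approximation on manifolds and fractals}, J. Math. Pures Appl. (9) \textbf{104} (2015), 83--101.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) \textbf{201} (2025), 515--549.

\bibitem{GMT} B. Green, F. Manners, and T. Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms \textbf{66} (2025); arXiv:2306.13403.

\bibitem{HL} Y. He and L. Liao, \emph{Hausdorff dimension of $\tau$-approximable points on self-similar sets in $\R^d$}, arXiv:2608.15686.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

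\bibitem{Korobov} N. M. Korobov, \emph{On the distribution of digits in periodic fractions}, Math. USSR-Sb. \textbf{18} (1972), 659--676.

\bibitem{LMP} E. Lindenstrauss, D. Meiri, and Y. Peres, \emph{Entropy of convolutions on the circle}, Ann. of Math. (2) \textbf{149} (1999), 871--904.

\bibitem{Mahler} K. Mahler, \emph{Some suggestions for further research}, Bull. Austral. Math. Soc. \textbf{29} (1984), 101--108.

\bibitem{Raghavan} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, arXiv:2512.11217.

\bibitem{Schleischitz} J. Schleischitz, \emph{On intrinsic and extrinsic rational approximation to Cantor sets}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 1560--1589; arXiv:1812.10689.

\bibitem{Tao} T. Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\end{thebibliography}

\end{document}
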